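\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cb}[1]{\langle\langle #1\rangle\rangle}
\newcommand{\W}{\mathcal W}
\newcommand{\R}{\mathcal R}
\allowdisplaybreaks

\title[Commutators and matrix weights from scalar $A_2$ bounds]{Sharp convex body domination and matrix weighted estimates for commutators from scalar $A_2$ bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a linear operator of which we know only that $\|T\|_{L^2(w)}\le\phi([w]_{A_2})$ for scalar weights. We prove convex body domination, with the optimal constant, for its commutators with several matrix symbols. We characterize the symbols and weights for which the commutators of all such operators are bounded. We also show that $\|T\|_{L^2(W)}\lesssim[W]_{A_2}^{1/2}\phi(C[W]_{A_2})$ for matrix weights, with a sharp analogue for every $1<p<\infty$. As a consequence we prove the two matrix weight Bloom inequality conjectured by Isralowitz, Rivera-R\'ios and S\'aez-Rivas, with the best power of the $A_p$ constant.
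\end{abstract}

\maketitle

\section{Introduction}

A weight $w$ on $\mathbb R^d$ is in $A_2$ when $[w]_{A_2}=\sup_Q\fint_Qw\fint_Qw^{-1}$ is finite, the supremum being over cubes. Many linear operators satisfy
\begin{equation}\label{H}
\|Tf\|_{L^2(w)}\le\phi([w]_{A_2})\|f\|_{L^2(w)},\qquad w\in A_2,\ f\in L^\infty_c,
\end{equation}
with a nondecreasing function $\phi$. By extrapolation, the analogous estimate for any one exponent $1<p<\infty$ implies \eqref{H} for some $\phi$. For Calder\'on--Zygmund operators $\phi$ is linear, by Hyt\"onen's $A_2$ theorem \cite{H}.

Matrix Muckenhoupt weights go back to Treil and Volberg \cite{TV}. For an a.e.\ positive definite $n\times n$ matrix function $W$ one sets $\|\vec f\|_{L^p(W)}=\|W^{1/p}\vec f\|_{L^p}$ and, following \cite{R},
\[
[W]_{A_p}=\sup_Q\fint_Q\Big(\fint_Q\|W^{1/p}(x)W^{-1/p}(y)\|^{p'}dy\Big)^{p/p'}dx .
\]
Nazarov, Petermichl, Treil and Volberg \cite{NPTV} introduced convex body domination and bounded Calder\'on--Zygmund operators on $L^2(W)$ by $[W]_{A_2}^{3/2}$. The exponent for general $p$ is $1+\frac1{p(p-1)}$ \cite{CIM}. It is sharp, by \cite{DPTV} for $p=2$ and by \cite{JQWX,BYY} for all $p$.

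Building on \cite{IPT}, Isralowitz, Rivera-R\'ios and S\'aez-Rivas \cite{IRS} studied commutators with several matrix symbols. They showed that convex body domination passes from an operator to its commutators. They showed the same for matrix weighted bounds, under a family of $BMO$ conditions of all orders, and they conjectured a Bloom inequality for iterated commutators. Related results for generalized commutators are in \cite{H2,CLM}.

The work closest to the present one is that of Laukkarinen and Lorist \cite{LL}. They prove that sparse domination implies convex body domination. They also observe that \eqref{H} gives an $(r,s)$ sparse bound with constant $\phi(Cr's')$, and point out that matrix weighted bounds and first order Bloom bounds follow qualitatively. As they note, the dependence on the weight is lost along the way. This route gives at best $[W]_{A_2}^{3/2}\phi(C[W]_{A_2}^2)$ on $L^2(W)$, which is $[W]_{A_2}^{7/2}$ for linear $\phi$. Our purpose is to obtain the optimal estimates from \eqref{H} alone.

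\section{Main Results}

\subsection{Convex body domination for higher order commutators}
Throughout, $T$ is a bounded linear operator on $L^2(\mathbb R^d)$ which satisfies \eqref{H} and acts componentwise on vectors. Constants may depend on $d,n,m,p$ and other fixed exponents, but never on $T$, $\phi$, the weights, or the parameters $A$ and $D$ below. We write $\av f_Q=\fint_Qf$, $\av f_{r,Q}=\av{|f|^r}_Q^{1/r}$ and
\[
\cb{\vec f}_{r,Q}=\{\av{\varphi\vec f}_Q:\av\varphi_{r',Q}\le1\}.
\]
The product of two such bodies is the largest modulus of an inner product of their elements.

For measurable $n\times n$ matrix functions $\vec B=(B_1,\dots,B_m)$, $m\ge1$, let $T_{\vec B}=[B_m,\dots[B_1,T]\dots]$. Define
\[
\Delta_0=I_n,\qquad \Delta_j(x,y)=B_j(x)\Delta_{j-1}(x,y)-\Delta_{j-1}(x,y)B_j(y),\qquad\Delta_{\vec B}=\Delta_m .
\]
Then $\Delta_{\vec B}(x,x)=0$. Expanding the recursion gives $\Delta_{\vec B}(x,y)=\Psi(x)\tilde\Psi(y)$ and $T_{\vec B}=\Psi T\tilde\Psi$. Here, as in \cite{IRS}, $\Psi$ is a row and $\tilde\Psi$ a column of $2^m$ blocks, each a signed product of symbols.

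\begin{theorem}\label{th:dom}
Let $D\ge2$ be an integer and $r=1+1/D$. If $\tilde\Psi\vec f,\Psi^*\vec g\in L^\infty_c$, there is a $\frac1{2\cdot3^d}$-sparse family $\mathcal S$ such that
\[
\int|\langle T_{\vec B}\vec f,\vec g\rangle|\lesssim\frac{\phi(CD)}{\sqrt D}\sum_{Q\in\mathcal S}|Q|\,\cb{\tilde\Psi\vec f}_{r,Q}\cb{\Psi^*\vec g}_{r,Q}.
\]
For every $\phi(t)=t^\kappa$ with $\kappa\ge\frac12$, the order of the constant is optimal.
\end{theorem}

This is the conclusion of \cite[Theorem 3]{IRS}, with no domination hypothesis on $T$. The constant obtained from \cite{LL} is $\phi(CD^2)$.

\subsection{Quantitative weighted estimates}
For $1<p<\infty$ and $A\ge1$ put
\[
A'=A^{p'-1},\qquad\bar A=\max\{A,A'\},\qquad\vartheta=\min\Big\{\frac1{p'},\frac1{p(p-1)}\Big\}.
\]
For a scalar or matrix kernel $K$ let
\[
\|K\|_{a_1,a_2,Q}=\Big(\fint_Q\Big(\fint_Q\|K(x,y)\|^{a_2}dy\Big)^{a_1/a_2}dx\Big)^{1/a_1},\qquad
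[K]_{p,A}=\sup_Q\|K\|_{p(1+\frac1A),\,p'(1+\frac1{A'}),\,Q}.
\]
This is a power bump condition in the spirit of Neugebauer \cite{N}.

\begin{theorem}\label{th:char}
Let $U,V$ be arbitrary matrix weights and $K(x,y)=V^{1/p}(x)\Delta_{\vec B}(x,y)U^{-1/p}(y)$.
\begin{enumerate}
\item[(a)] For every $A\ge1$,
\[
\|T_{\vec B}\|_{L^p(U)\to L^p(V)}\lesssim A^{\vartheta-1/p}\,\phi(C\bar A)\,[K]_{p,A}.
\]
\item[(b)] If $T_{\vec B}:L^p(U)\to L^p(V)$ is bounded for every $T$ satisfying \eqref{H} with some $\phi$, then $[K]_{p,A}<\infty$ for some $A$.
\end{enumerate}
\end{theorem}

Thus one condition of top order is necessary and sufficient. The hypotheses of \cite[Theorem 5]{IRS} imply it: the proof given there produces $W\in A_p$ with $\|K(x,y)\|\le C\|W^{1/p}(x)W^{-1/p}(y)\|$, and \eqref{Wbump} below applies. Qualitative sufficiency also follows by combining \cite{LL} with the bump arguments of \cite{H2,CLM}. The point of (a) is its constant, which is smaller than what Theorem \ref{th:dom} yields. The same proof gives the following transference theorem.

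\begin{theorem}\label{th:transfer}
If $1<p<\infty$ and $A=[W]_{A_p}<\infty$, then $\|T\|_{L^p(W)\to L^p(W)}\lesssim A^{\vartheta}\phi(C\bar A)$. In particular,
\[
\|T\|_{L^2(W)\to L^2(W)}\lesssim[W]_{A_2}^{1/2}\,\phi(C[W]_{A_2}).
\]
\end{theorem}

Since $A^\vartheta\bar A=A^{1+\frac1{p(p-1)}}$, the bounds of \cite{NPTV,CIM} hold for \emph{every} linear operator with a linear scalar $A_2$ bound.

We turn to scalar symbols. With the reducing matrices of Section \ref{sec:prelim}, let
\[
\|b\|_{\eta}=\sup_Q\|\R_{Q,V}\R_{Q,U}^{-1}\|^{\eta}\fint_Q|b-\av b_Q|,\qquad0\le\eta\le1 .
\]
Then $\|b\|_0=\|b\|_{BMO}$, and $\|b\|_{1/m}$ is the norm $\|b\|_{BMO^p_{V,U,m}}$ of \cite{IRS}.

\begin{theorem}\label{th:bloom}
Let $U,V\in A_p$ and $A=\max\{[U]_{A_p},[V]_{A_p}\}$. If $\eta_i\ge0$ and $\eta_1+\dots+\eta_m=1$, then for scalar symbols $\vec b=(b_1,\dots,b_m)$,
\[
\|T_{\vec b}\|_{L^p(U)\to L^p(V)}\lesssim A^\vartheta\bar A^{\,m}\phi(C\bar A)\prod_{i=1}^m\|b_i\|_{\eta_i}.
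\]
\end{theorem}

Write $T^m_b$ when all the symbols equal $b$. The choice $\eta_i=1/m$ proves the conjecture stated after Theorem 6 of \cite{IRS}, with the $m$th power of the norm that homogeneity requires, and under a scalar hypothesis on $T$. The choice $(1,0,\dots,0)$ contains that theorem itself. For scalar weights and Calder\'on--Zygmund operators, such inequalities are in \cite{LOR19,Li}.

\begin{theorem}\label{th:sharp}
Let $H$ be the Hilbert transform. There is $b\in BMO(\mathbb R)$ such that, for all $1<p<\infty$, $m\ge0$ and large $A$, some $2\times2$ weight with $[W]_{A_p}\lesssim A$ satisfies
\[
\|H_b^m\|_{L^p(W)\to L^p(W)}\gtrsim A^\vartheta\bar A^{\,m+1}=A^{1+\frac1{p(p-1)}+m\max\{1,\frac1{p-1}\}}.
\]
\end{theorem}

The case $m=0$ is the known one. Theorem \ref{th:sharp} shows that Theorem \ref{th:bloom} is optimal for all $p$ and $m$, and hence so is Theorem \ref{th:char}(a), from which it is derived. Moreover $H^m_b$ satisfies \eqref{H} with $\phi(t)=Ct^{m+1}$ \cite{CPP}, so Theorem \ref{th:transfer} is attained for every positive integer power.

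\begin{remark}
Theorem \ref{th:dom} concerns forms; we do not obtain the pointwise domination of \cite[Theorem 1]{IRS} from \eqref{H}. We do not determine the best separate powers of $[U]_{A_p}$ and $[V]_{A_p}$ in Theorem \ref{th:bloom}. For $p\ne2$ we do not know whether $\phi(C\bar A)$ in Theorem \ref{th:transfer} can be replaced by $\sup_{[w]_{A_p}\le CA}\|T\|_{L^p(w)}$.
\end{remark}

Section \ref{sec:prelim} collects the tools. Section \ref{sec:key} contains the main new argument, an entropy estimate which treats $D$ stopping generations at once. Section \ref{sec:bmo} deals with $BMO$ spaces. The upper bounds and the converse are proved in Section \ref{sec:proofs}, and the examples are in Section \ref{sec:sharp}.

\section{Definitions and preliminaries}\label{sec:prelim}

We write $\Lambda(f,g)=\int gTf=\int fT^tg$. The transpose $T^t$ also satisfies \eqref{H}. As usual $M$ is the uncentered maximal operator over cubes and $M_rf=M(|f|^r)^{1/r}$. From now on $D\ge2$ is an integer and $r=1+1/D$.

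\subsection{Matrix weights}
A reducing matrix $\R_{Q,W}$ is a positive definite matrix such that $\|\R_{Q,W}X\|\simeq\av{\|W^{1/p}X\|}_{p,Q}$ for all constant matrices $X$. If $[W]_{A_p}\le A$, then the scalar weights $|W^{1/p}e|^p$ and $|W^{-1/p}e|^{p'}$ have $A_p$ and $A_{p'}$ constants $\lesssim A$ and $\lesssim A'$, respectively; see \cite{G,R}. The sharp reverse H\"older inequality \cite{HPR} says that $\av w_{1+c/[w]_{A_p},Q}\le2\av w_Q$. Hence, for a small $c_0>0$,
\begin{equation}\label{RH}
\av{\|W^{1/p}\R_{Q,W}^{-1}\|}_{p(1+c_0/A),Q}\lesssim1,\qquad
\av{\|\R_{Q,W}W^{-1/p}\|}_{p'(1+c_0/A'),Q}\lesssim A^{1/p}.
\end{equation}
Fix $C_1$ with $\max\{C_1^{-1},C_1^{1-p'}\}\le c_0/2$. Then
\begin{equation}\label{Wbump}
[W^{1/p}(x)W^{-1/p}(y)]_{p,C_1A}\lesssim A^{1/p}.
\end{equation}

\subsection{Kernels of finite rank}
For $K(x,y)=\sum_{i=1}^N\xi_i(x)\zeta_i(y)$ let $T_Kf=\sum_i\xi_iT(\zeta_if)$ be the generalized commutator of \cite{H2}. Constants may depend on $N$. The entries of $V^{1/p}T_{\vec B}U^{-1/p}$ and of $W^{1/p}TW^{-1/p}$ have this form.

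A \emph{test function} is a simple function $f$ of bounded support such that all $\xi_i,\zeta_i$ are bounded on $\{f\ne0\}$. Test functions are dense in $L^p$. We let $\|T_K\|_p$ be the norm of the form $\int gT_Kf$ on test functions in $L^p\times L^{p'}$, and the norms in our theorems are understood in this way. By bilinearity, the form depends only on the function $g(x)K(x,y)f(y)$.

For $1<a_1,a_2<\infty$ let $\|K\|^\vee_{a_1,a_2,Q}$ be the supremum of $|\fint_Q\fint_Qg(x)K(x,y)f(y)|$ over $\av g_{a_1',Q}\le1$ and $\av f_{a_2',Q}\le1$. The next lemma is a form of the Auerbach reduction in \cite{LL}.

\begin{lemma}\label{lem:auer}
If $\|K\|_{a_1,a_2,Q}<\infty$, then $K=\sum_{i=1}^N\xi_{Q,i}\otimes\zeta_{Q,i}$ on $Q\times Q$, where the new factors are linear combinations of the old ones and
\[
\av{\xi_{Q,i}}_{a_1,Q}\le\|K\|^\vee_{a_1,a_2,Q},\qquad\av{\zeta_{Q,i}}_{a_2,Q}\le1 .
\]
In particular $\|K\|^\vee_{a_1,a_2,Q}\le\|K\|_{a_1,a_2,Q}\le N\|K\|^\vee_{a_1,a_2,Q}$.
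\end{lemma}

\begin{proof}
In a shortest representation on $Q\times Q$, each $\zeta_i$ is a linear combination of sections $K(x,\cdot)$, so it lies in $L^{a_2}(Q,dy/|Q|)$. Take an Auerbach basis $\zeta_{Q,i}$ of their span. By Hahn--Banach its coordinate functionals are given by functions $\varphi_i$ with $\av{\varphi_i}_{a_2',Q}=1$. Set $\xi_{Q,i}(x)=\av{K(x,\cdot)\varphi_i}_Q$.
\end{proof}

\subsection{Two consequences of the scalar estimate}
The first lemma uses the classical averaging onto multiplication operators.

\begin{lemma}\label{lem:diag}
There is a function $\mu$ with $\|\mu\|_\infty\le\phi(1)$ such that $\|T-\mu\|_{L^p\to L^p}\lesssim A^{-1/p}\phi(C\bar A)$ for all $1<p<\infty$ and $A\ge1$.
\end{lemma}

\begin{proof}
Sharp extrapolation \cite{DGPP} gives $\|T\|_{L^p(w)}\lesssim\phi(C\bar A)$ when $[w]_{A_p}\le A$. Taking $w=A\chi_E+\chi_{E^c}$ we get $\|\chi_ET\chi_{E^c}\|_{L^p\to L^p}\lesssim A^{-1/p}\phi(C\bar A)$ for every measurable $E$.

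Let $T_j=\sum_Q\chi_QT\chi_Q$, the sum being over dyadic cubes of side $2^{-j}$. If $E$ contains each of these cubes independently with probability $\frac12$, then $T-T_j=4\,\mathbb E\,\chi_ET\chi_{E^c}$ weakly. A weak operator limit point of $(T_j)$ on $L^2$ commutes with all dyadic indicators. It is therefore multiplication by some $\mu$ with $\|\mu\|_\infty\le\phi(1)$. The $L^p$ bounds for $T-T_j$ pass to the limit.
\end{proof}

The operator $T-\mu$ satisfies \eqref{H} with $2\phi$, and
\begin{equation}\label{diag}
T_K=(T-\mu)_K+\mu\sum_i\xi_i\zeta_i .
\end{equation}

In \cite{LL} the weight $M_rg/M_rf$ is used, whose $A_2$ constant is $\lesssim D^2$. Under a support condition, a modified weight has constant $\lesssim D$.

\begin{lemma}\label{lem:scalar}
Let $f,g\in L^\infty_c$ with $fg=0$. Suppose that $\av g_{r,P}\le1$ for every cube $P$ meeting $\{f\ne0\}$. Then
\[
|\Lambda(f,g)|\lesssim\frac{\phi(CD)}{\sqrt D}\Big(\int|f|\Big)^{1/2}\Big(\int|g|M_rf\Big)^{1/2}.
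\]
\end{lemma}

\begin{proof}
Assume $f\not\equiv0$. Let $w_1=|f|+D^{-1}M_rf$, $w_2=1+|g|+D^{-1}M_rg$ and $w=w_2/w_1$. By Coifman and Rochberg \cite{CR}, $\av{M_rf}_P\lesssim r'\inf_PM_rf$. Thus for every cube $P$,
\[
\av{w_1}_P\lesssim\inf_PM_rf\le D\inf_Pw_1,\qquad\av{w_2}_P\lesssim1+\inf_PM_rg\le D\inf_Pw_2 .
\]
If $3P$ meets $\{f\ne0\}$, then $\av{w_2}_P\lesssim\av{w_2}_{3P}\lesssim1\le\inf_Pw_2$. Otherwise $w_1=D^{-1}M_rf$ is comparable to a constant on $P$. In both cases
\[
\av w_P\av{w^{-1}}_P\le\frac{\av{w_1}_P}{\inf_Pw_1}\,\frac{\av{w_2}_P}{\inf_Pw_2}\lesssim D .
\]
Finally $\int|f|^2w\le\int|f|w_2\le3\int|f|$ and $\int|g|^2w^{-1}\le\int|g|w_1=D^{-1}\int|g|M_rf$. Apply \eqref{H}.
\end{proof}

\subsection{Stopping sets}
Given bounded open sets $\Omega_0\supset\Omega_1\supset\cdots$, let $\W_k$ be the family of maximal dyadic cubes with $10Q\subset\Omega_k$. We call the sequence a \emph{tower} if $|Q\cap\Omega_{k+1}|\le\frac14|Q|$ for all $Q\in\W_k$. Each cube of $\W_{k+1}$ lies in a cube of $\W_k$, so
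\begin{equation}\label{decay}
|Q\cap\Omega_{k+j}|\le4^{-j}|Q|,\qquad Q\in\W_k .
\end{equation}
For $Q\in\W_k$ we have $21Q\not\subset\Omega_k$, so every point of $6Q$ is at distance $\simeq\ell(Q)$ from $\Omega_k^c$. Hence intersecting cubes $5Q$ of one generation have comparable sizes, and $\W_k$ splits into boundedly many subfamilies in which the cubes $5Q$ are disjoint.

For an arbitrary cube $P$ let $k(P)$ be the largest $k$ with $30P\subset\Omega_k$, or $-1$ if there is none. If $Q\in\W_k$ and $P$ meets $3Q$, then
\begin{equation}\label{size}
k(P)\ge k\ \Longrightarrow\ \ell(P)<\ell(Q),\qquad k(P)<k\ \Longrightarrow\ \ell(Q)<10\,\ell(P).
\end{equation}
Indeed, otherwise $21Q\subset30P$ in the first case and $30P\subset10Q$ in the second.

Fix $3^d$ shifted dyadic lattices $\mathcal D$ with $M\lesssim\sum_{\mathcal D}M^{\mathcal D}$. Let $\mathcal V_k(\mathcal D)$ be the family of maximal $R\in\mathcal D$ with $30R\subset\Omega_k$. It is a partition of $\Omega_k$.

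\begin{lemma}\label{lem:tower}
Let $\Omega_0$ be given. Attach to each dyadic cube $Q$ a bounded number of functions $0\le\psi\in L^1(3Q)$, and fix at most two bounded functions $h\ge0$. There are a tower and a constant $L\simeq1$ such that, for every $k$, the following hold outside $\Omega_{k+1}$:
\begin{enumerate}
\item[(i)] $M(\psi\chi_{3Q})\le L\av\psi_{3Q}$ if $Q\in\W_k$ and $\psi$ is attached to $Q$;
\item[(ii)] $M(h\chi_R)\le L\av h_R$ if $R=3Q$ with $Q\in\W_k$, or if $R\in\mathcal V_k(\mathcal D)$ for some $\mathcal D$.
\end{enumerate}
\end{lemma}

When (ii) holds we say that the tower is \emph{adapted} to $h$.

\begin{proof}
Let $\Omega_{k+1}$ be the union of the open sets on which these inequalities fail. For $L\ge2^d$, each set associated with a cube $R$ (including $R=3Q$) lies in $2R\subset\Omega_k$ and has measure $\lesssim|R|/L$. A cube of $\W_k$ meets boundedly many of the cubes $2R$, all of size comparable to its own. Take $L$ large.
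\end{proof}

A \emph{separated pair} for $Q\in\W_k$ is a pair of bounded functions $(f_Q,g_Q)$ vanishing outside $3Q$, with $f_Qg_Q=0$, such that no cube $P$ with $k(P)>k$ meets both $\{f_Q\ne0\}$ and $\{g_Q\ne0\}$. The next lemma combines Lerner's localization \cite{Le} with a randomization of the kind used in \cite{LL}.

\begin{lemma}\label{lem:dec}
Let $f,g$ be test functions, and suppose Lemma \ref{lem:auer} applies to $K$ on every cube. Let $\Omega_0$ be a large enough open cube centered at $0$. For every tower there are separated pairs with $|f_{Q,i}|\le|\zeta_{3Q,i}f|$ and $|g_{Q,i}|\le|\xi_{3Q,i}g|$ such that
\[
\Big|\int gT_Kf\Big|\lesssim\sum_{i,k}\sum_{Q\in\W_k}\Big(|\Lambda(\zeta_{3Q,i}f\chi_{3Q\setminus\Omega_{k+1}},\,\xi_{3Q,i}g\chi_{Q\setminus\Omega_{k+1}})|+|\Lambda(f_{Q,i},g_{Q,i})|\Big).
\]
\end{lemma}

We call the first summands the \emph{local terms}.

\begin{proof}
Let $I_Q=\int_QgT_K(f\chi_{3Q})$. For large $\Omega_0$ we have $\int gT_Kf=\sum_{Q\in\W_0}I_Q$. Boundedness on $L^2$ gives $\sum_{Q\in\W_k}|I_Q|=O(|\Omega_k|)$, which tends to $0$. So it suffices to estimate $I_Q-\sum_{Q'}I_{Q'}$, where $Q\in\W_k$ and $Q'$ runs over the cubes of $\W_{k+1}$ inside $Q$. With $\varphi=\zeta_{3Q,i}f$ and $\psi=\xi_{3Q,i}g$, this difference is the sum over $i$ of the local term and of
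\[
\Lambda(\varphi\chi_{3Q\cap\Omega_{k+1}},\psi\chi_{Q\setminus\Omega_{k+1}})+\sum_{Q'}\Lambda(\varphi\chi_{3Q\setminus3Q'},\psi\chi_{Q'}).
\]
The first pair here is separated.

For the sum, select each $Q'$ independently with probability $\frac12$. Let $X$ be the union of the selected cubes, and let $Y$ be $3Q$ minus the union of their triples. The function $\nu=\sum_{Q'}\chi_{3Q'}$ is bounded by a dimensional constant, and
\[
\mathbb E\big[\mathbf 1_{\{Q'\text{ is selected}\}}\,2^{\nu}\chi_Y\big]=\tfrac12\chi_{3Q\setminus3Q'} .
\]
By continuity on $L^2$, the sum equals $2\,\mathbb E\,\Lambda(2^\nu\varphi\chi_Y,\psi\chi_X)$. These pairs are separated: if $k(P)>k$ and $P$ meets $Q'$, then $P\subset3Q'$ by \eqref{size}. Choose a realization whose modulus is at least the mean. Keep the larger of the two terms, and divide by a constant.
\end{proof}

\section{Key Lemma relating stopping generations and entropy}\label{sec:key}

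Lemma \ref{lem:scalar} costs $D^{-1/2}\phi(CD)$ for one generation, so the triangle inequality costs $D^{1/2}\phi(CD)$ for $D$ generations. We show that $\phi(CD)$ is enough, with a further gain if a typical point takes part in only a fraction $\theta$ of the generations.

\begin{lemma}\label{lem:key}
Consider a tower adapted to $h$, and $Q_0\in\W_{k_0}$ with $\av h_{5Q_0}\le1$. Let $\mathcal Q$ be a finite family of subcubes of $Q_0$ from the generations $k_0\le k<k_0+D$. For $Q\in\mathcal Q\cap\W_k$ let $(\chi_{Z_Q},g_Q)$ be a separated pair with $M_rg_Q\le1$ outside $\Omega_{k+1}$. If $0<\theta\le1$ and
\begin{equation}\label{freq}
\sum_{Q\in\mathcal Q}\int_{Z_Q}h\le C_0\theta D|Q_0|,
\end{equation}
then
\[
\sum_{Q\in\mathcal Q}\int_{Z_Q}h^{1/r}|T^tg_Q|\lesssim\phi(CD)\Big(\theta^{1-1/D}\log\frac e\theta\Big)^{1/2}|Q_0| .
\]
Here $C_0\ge1$ is a dimensional constant for which \eqref{freq} always holds with $\theta=1$.
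\end{lemma}

\begin{proof}
We may assume that the cubes $5Q$ are disjoint within each generation of $\mathcal Q$. The hypothesis on $g_Q$ gives $\av{g_Q}_{r,3Q}\le1$, and $\av{g_Q}_{r,P}\lesssim1$ whenever $k(P)\le k$.

\emph{Step 1: sorting points by their phases.}
Choose $\omega_Q:Z_Q\to\{\pm1,\pm i\}$ such that $|T^tg_Q|\le\sqrt2\operatorname{Re}(\omega_QT^tg_Q)$ on $Z_Q$, and extend it by zero. For signs $\epsilon_Q$ put
\[
\omega_k=\sum_{Q\in\mathcal Q\cap\W_k}\epsilon_Q\omega_Q,\qquad g_k=\sum_{Q\in\mathcal Q\cap\W_k}\epsilon_Qg_Q .
\]
Averaging over the signs removes the cross terms. So for some choice of signs, the sum to be estimated is at most $\sqrt2\,|\sum_k\Lambda(h^{1/r}\omega_k,g_k)|$.

For $z=(z_k)_{k_0\le k<k_0+D}\in\{0,\pm1,\pm i\}^D$ let $|z|=\sum_k|z_k|$ and
\[
Y_z=\{y\in3Q_0:\omega_k(y)=z_k\text{ for all }k\},\qquad h_z=h\chi_{Y_z},\qquad G_z=\sum_kz_kg_k .
\]
Then
\begin{equation}\label{types}
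\sum_k\Lambda(h^{1/r}\omega_k,g_k)=\sum_{z\ne0}\Lambda(h_z^{1/r},G_z),\qquad\sum_z|z|\int h_z\lesssim\theta D|Q_0|,\qquad\int|G_z|\lesssim|z||Q_0| .
\end{equation}

\emph{Step 2: averages of $G_z$.}
Let $s_j=\sum_{k\ge j}2^{j-k}|z_k|$, so that $s_j\le2$ and $\sum_js_j\le2|z|$. We claim that $G_z=0$ on $Y_z$ and
\begin{equation}\label{Gz}
\av{G_z}_{r,P}\lesssim s_{k(P)}\qquad\text{for every cube $P$ meeting }Y_z .
\end{equation}
Suppose $z_k\ne0$. Every point of $Y_z$ then lies in some $Z_Q$ of generation $k$, and $g_k$ vanishes there. This proves the first assertion.

Now let $P$ meet $Y_z$, and hence some such $Z_Q$. If $k\le k(P)$, then $P\subset5Q$ by \eqref{size}, so $g_k=\pm g_Q$ on $P$. By separation $g_k=0$ on $P$ if $k<k(P)$, while $\av{g_k}_{r,P}\lesssim1$ if $k=k(P)$.

If $k>k(P)$, consider the cubes of $\W_k$ whose triples meet $P$. Their ancestors in $\W_{k(P)+1}$ lie in a fixed dilate of $P$, by \eqref{size}. So \eqref{decay} gives $\int_P|g_k|^r\lesssim4^{k(P)-k}|P|$, and $\av{g_k}_{r,P}\lesssim2^{k(P)-k}$ because $r\le2$. Summing over $k$ proves \eqref{Gz}.

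\emph{Step 3: reduction to a maximal function.}
We have $\sum_z\int h_z^{1/r}\le|5Q_0|$. By Lemma \ref{lem:scalar} and Cauchy--Schwarz,
\[
\sum_z|\Lambda(h_z^{1/r},G_z)|\lesssim\phi(CD)|Q_0|^{1/2}\Big(\frac1D\sum_z\int|G_z|(Mh_z)^{1/r}\Big)^{1/2}.
\]
For $x\ge0$ and $\delta>0$ we have $x^{1/r}\le\delta+\delta^{1-r}x$. Take $\delta=5^{-D}\theta$, so that $\delta^{1-r}=5\theta^{-1/D}$. There are $5^D$ values of $z$, so $\delta\sum_z\int|G_z|\lesssim\theta D|Q_0|$. It remains to prove, for each lattice $\mathcal D$,
\begin{equation}\label{entropy}
\sum_{z\ne0}\int|G_z|M^{\mathcal D}h_z\lesssim\theta D\log\frac e\theta\,|Q_0| .
\end{equation}

\emph{Step 4: an exponential estimate.}
Fix $z$. Choose disjoint sets $E_P\subset P$, indexed by the cubes $P\in\mathcal D$ which meet $Y_z$, such that $M^{\mathcal D}h_z\le2\sum_P\av{h_z}_P\chi_{E_P}$. Then
\[
\int|G_z|M^{\mathcal D}h_z\le2\int h_zS_z,\qquad S_z=\sum_Pc_P\chi_P,\qquad c_P=\frac1{|P|}\int_{E_P}|G_z| .
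\]
We claim that
\begin{equation}\label{exp}
\int_{3Q_0}h\,e^{cS_z}\le e^{C|z|}|5Q_0| .
\end{equation}
Let $S^k$ be the part of $S_z$ with $k(P)=k$. It vanishes if $s_k=0$, in particular for $k\ge k_0+D$. The cubes with $k(P)<k_0$ have $|P|\gtrsim|Q_0|$ by \eqref{size}. By \eqref{types} they contribute at most $C|z|$ to $S_z$.

Let $k\ge k_0$ and $s_k>0$. Applying \eqref{Gz} to the maximal cubes in the sum, we get
\[
\sum_{P\subset P',\,k(P)=k}c_P|P|\lesssim s_k|P'|,\qquad P'\in\mathcal D .
\]
Let $R\in\mathcal V_k(\mathcal D)$. Every $P$ with $k(P)=k$ which meets $R$ lies in $R$. The John--Nirenberg inequality therefore gives $\fint_Re^{2cS^k/s_k}\le2$ for a small constant $c$.

The function $S^k$ is constant on each $R'\in\mathcal V_{k+1}(\mathcal D)$. By maximality, a fixed dilate of $R'$ leaves $\Omega_{k+1}$. So Lemma \ref{lem:tower}(ii) gives $\av h_{R'}\lesssim\av h_R$ for $R'\subset R$, and also $h\lesssim\av h_R$ a.e.\ on $R\setminus\Omega_{k+1}$. Hence $\int_Rhe^{2cS^k/s_k}\lesssim\int_Rh$. Since $s_k\le2$, Jensen's inequality yields
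\[
\int_Rh\,e^{cS^k}\le e^{Cs_k}\int_Rh .
\]
Using again that $S^k$ is constant on each $R'$, downward induction on $k$ gives
\[
\int_Rh\exp\Big(c\sum_{j\ge k}S^j\Big)\le\exp\Big(C\sum_{j\ge k}s_j\Big)\int_Rh,\qquad R\in\mathcal V_k(\mathcal D).
\]
The cubes of $\mathcal V_{k_0}(\mathcal D)$ which meet $3Q_0$ cover it and lie in $5Q_0$. Summing over them proves \eqref{exp}.

\emph{Step 5: the entropy bound.}
We use the inequality $x\le y+e^{x-y}$, which underlies the Gibbs variational principle. Take $x=cS_z$ and $y=y_z=4\theta D+|z|(C+\log\frac1\theta)$, with $C$ as in \eqref{exp}. Then
\[
c\sum_{z\ne0}\int h_zS_z\le\sum_zy_z\int h_z+|5Q_0|\,e^{-4\theta D}\sum_{z\ne0}\theta^{|z|}.
\]
By \eqref{types} the first sum is $\lesssim\theta D\log(e/\theta)|Q_0|$. For the second,
\[
e^{-4\theta D}\sum_{z\ne0}\theta^{|z|}=e^{-4\theta D}\big((1+4\theta)^D-1\big)\le4\theta D .
\]
This proves \eqref{entropy} and the lemma.
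\end{proof}

We now sum over all generations.

\begin{proposition}\label{prop:sum}
Let $1<q<2$, $\alpha,\beta\ge1$ and $D\ge C_q\max\{\alpha,\beta\}$, with $C_q$ large. Let $F,G\ge0$ be simple functions of bounded support with integral $1$. Let $\lambda_Q,\sigma_Q\ge0$ satisfy
\begin{equation}\label{ls}
\av{\lambda_Q}_{1+1/\alpha,3Q}+\av{\sigma_Q}_{1+1/\beta,3Q}\lesssim1 .
\end{equation}
Consider a tower adapted to $h=F^{1/r}$, with $(G^{1/q'}\lambda_Q^{1/q})^r$ attached to $Q$. If $(f_Q,g_Q)$ are separated pairs with $|f_Q|\le F^{1/q}\sigma_Q^{1/q'}$ and $|g_Q|\le G^{1/q'}\lambda_Q^{1/q}$, then
\[
\sum_k\sum_{Q\in\W_k}|\Lambda(f_Q,g_Q)|\lesssim\phi(CD)\,(\alpha/D)^{1/q'} .
\]
\end{proposition}

\begin{proof}
It suffices to consider finitely many nonzero terms. Put $\gamma_Q=\av{G^{1/q'}\lambda_Q^{1/q}}_{r,3Q}$ and $\frac1\tau=1+\frac1{4\alpha}$. For $D\ge8\alpha$,
\[
\frac1{q'\tau}+\frac{\alpha}{q(\alpha+1)}\le1-\frac1{8\alpha}\le\frac1r ,
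\]
so H\"older's inequality gives $\gamma_Q^{q'}\lesssim\av{G^\tau}_{3Q}^{1/\tau}$. The sets $Q\setminus\Omega_{k+1}$ are disjoint, and therefore
\begin{equation}\label{gsum}
\sum_Q\gamma_Q^{q'}|Q|\lesssim\int M(G^\tau)^{1/\tau}\lesssim\alpha .
\end{equation}

Fix $l\ge0$ and $Q_0\in\W_{lD}$ with $\av h_{5Q_0}>0$. Let $\mathcal Q$ consist of our cubes inside $Q_0$ from the generations $lD\le k<(l+1)D$. Set
\[
\tilde h=\frac h{\av h_{5Q_0}},\qquad\tilde g_Q=\frac{g_Q}{L\gamma_Q},\qquad u_Q=\gamma_Q\,\sigma_Q^{1/q'}\,\tilde h^{\frac rq-\frac1r}\chi_{\{f_Q\ne0\}} .
\]
Then $M_r\tilde g_Q\le1$ outside $\Omega_{k+1}$, and
\[
|\Lambda(f_Q,g_Q)|\le L\av h_{5Q_0}^{r/q}\int u_Q\tilde h^{1/r}|T^t\tilde g_Q| .
\]
We have $u_Q^{q'}\tilde h\le\gamma_Q^{q'}\sigma_Q\tilde h^\kappa\chi_{3Q}$, where
\[
0<\kappa=(r-1)(q'-1)+q'\Big(1-\frac1r\Big)\le\frac{2q'}D\le\frac1{\beta+1}.
\]
By Lemma \ref{lem:tower}(ii), $\av h_{3Q}$ grows by at most a constant factor from one generation to the next. Thus $\av{\tilde h}_{3Q}\le C^D$ on $\mathcal Q$, and H\"older's inequality gives
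\begin{equation}\label{umom}
\int u_Q^{q'}\tilde h\lesssim\gamma_Q^{q'}|Q|\av{\tilde h}_{3Q}^\kappa\lesssim\gamma_Q^{q'}|Q| .
\end{equation}

Define $u_*$ by $u_*^{q'}D|Q_0|=\sum_{\mathcal Q}\int u_Q^{q'}\tilde h$. Apply Lemma \ref{lem:key} to the sets $\{0<u_Q\le u_*\}$ with $\theta=1$. For $j\ge0$, apply it to the sets $\{2^ju_*<u_Q\le2^{j+1}u_*\}$ with $\theta=2^{-jq'}$. Since $q'>2$, the series
\[
\sum_{j\ge0}2^j\,2^{-jq'(1-1/D)/2}(1+j)^{1/2}
\]
is bounded uniformly for $D\ge C_q$. Hence $\sum_{\mathcal Q}\int u_Q\tilde h^{1/r}|T^t\tilde g_Q|\lesssim\phi(CD)u_*|Q_0|$. With \eqref{umom} this gives
\begin{equation}\label{block}
\sum_{Q\in\mathcal Q}|\Lambda(f_Q,g_Q)|\lesssim\phi(CD)\big(\av h_{5Q_0}^r|Q_0|\big)^{1/q}\Big(\frac1D\sum_{Q\in\mathcal Q}\gamma_Q^{q'}|Q|\Big)^{1/q'} .
\end{equation}

Finally let $h^j=h\chi_{\Omega_{jD}\setminus\Omega_{(j+1)D}}$, so that $h=\sum_{j\ge0}h^{l+j}$ a.e.\ on $5Q_0$. By \eqref{decay}, $|5Q_0\cap\Omega_{(l+j)D}|\lesssim4^{-jD}|Q_0|$. As $D/r'\ge\frac12$, we get $\av{h^{l+j}}_{5Q_0}\lesssim2^{-j}\av{h^{l+j}}_{r,5Q_0}$. Minkowski's inequality and bounded overlap yield
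\[
\Big(\sum_l\sum_{Q_0\in\W_{lD}}\av h^r_{5Q_0}|Q_0|\Big)^{1/r}\lesssim\sum_{j\ge0}2^{-j}\Big(\sum_l\int(h^{l+j})^r\Big)^{1/r}\lesssim1 .
\]
Now sum \eqref{block} over $l$ and $Q_0$, using H\"older's inequality and \eqref{gsum}.
\end{proof}

\section{$BMO$ spaces}\label{sec:bmo}

The following is a bumped and quantitative counterpart of the John--Nirenberg theorem for scalar symbols in \cite{IRS}.

\begin{proposition}\label{prop:bmo}
In the setting of Theorem \ref{th:bloom}, the kernel
$K(x,y)=V^{1/p}(x)U^{-1/p}(y)\prod_i(b_i(x)-b_i(y))$
satisfies
\[
[K]_{p,2C_1A}\lesssim A^{1/p}\bar A^{\,m}\prod_i\|b_i\|_{\eta_i}.
\]
\end{proposition}

\begin{proof}
Let $a_1,a_2$ be the exponents in $[\,\cdot\,]_{p,C_1A}$. We first show that if $0<\eta\le1$ and $\|b\|_\eta=1$, then
\begin{equation}\label{one}
\Big\|\,|b(x)-b(y)|^{1/\eta}\,V^{1/p}(x)U^{-1/p}(y)\Big\|_{a_1,a_2,Q}\lesssim A^{1/p}\bar A^{1/\eta}.
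\end{equation}
The matrix norm of this kernel is $\lesssim X(x)\|\R_{Q,U}U^{-1/p}(y)\|+\|V^{1/p}(x)\R_{Q,V}^{-1}\|Y(y)$, where
\[
X=|b-\av b_Q|^{1/\eta}\|V^{1/p}\R_{Q,U}^{-1}\|,\qquad Y=|b-\av b_Q|^{1/\eta}\|\R_{Q,V}U^{-1/p}\| .
\]
By \eqref{RH} it suffices to prove $\av X_{a_1,Q}\lesssim A^{1/\eta}$ and $\av Y_{a_2,Q}\lesssim A^{1/p}(A')^{1/\eta}$.

Iterating the Calder\'on--Zygmund decomposition, as in \cite{LOR17}, gives nested generations $\mathcal S_0=\{Q\},\mathcal S_1,\dots$ of disjoint cubes. Their unions $O_j$ satisfy $|P\cap O_{j+1}|\le\frac12|P|$ for $P\in\mathcal S_j$, and
\[
|b-\av b_Q|\chi_Q\lesssim\sum_j\sum_{P\in\mathcal S_j}\av{|b-\av b_P|}_P\chi_P\le\sum_j\sum_{P\in\mathcal S_j}\|\R_{P,V}\R_{P,U}^{-1}\|^{-\eta}\chi_P .
\]
By submultiplicativity, $X^\eta\lesssim\sum_jX_j^\eta$ and $Y^\eta\lesssim\sum_jY_j^\eta$ on $Q$, where
\[
X_j=\sum_{P\in\mathcal S_j}\chi_P\|V^{1/p}\R_{P,V}^{-1}\|\,\|\R_{P,U}\R_{Q,U}^{-1}\|,\qquad
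Y_j=\sum_{P\in\mathcal S_j}\chi_P\|\R_{Q,V}\R_{P,V}^{-1}\|\,\|\R_{P,U}U^{-1/p}\| .
\]

Use \eqref{RH} on each $P$, and then H\"older's inequality and \eqref{RH} on $Q$. This gives
\[
\av{X_j}_{a_1,Q}\lesssim\av{\chi_{O_j}\|U^{1/p}\R_{Q,U}^{-1}\|}_{a_1,Q}\lesssim2^{-cj/A}.
\]
By Minkowski's inequality in $L^{a_1/\eta}$, we get $\av X_{a_1,Q}^\eta\lesssim\sum_j2^{-c\eta j/A}\lesssim A$.

For $Y$ let $\rho=\|\R_{Q,V}V^{-1/p}\|$ and $y_j=\av{\rho\chi_{O_j\setminus O_{j+1}}}_{a_2,Q}$. Average the inequality $\|\R_{Q,V}\R_{P,V}^{-1}\|\le\rho\,\|V^{1/p}\R_{P,V}^{-1}\|$ over $P\setminus O_{j+1}$. By H\"older's inequality,
\[
\|\R_{Q,V}\R_{P,V}^{-1}\|\lesssim\av{\rho\chi_{P\setminus O_{j+1}}}_{a_2,P},\qquad\text{and so}\qquad\av{Y_j}_{a_2,Q}\lesssim A^{1/p}y_j .
\]
Since $|O_j|\le2^{-j}|Q|$, H\"older's inequality and \eqref{RH} give $\sum_j2^{cj/A'}y_j^{a_2}\lesssim A^{a_2/p}$ for small $c$. Applying H\"older's inequality in $j$,
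\[
\av Y_{a_2,Q}\lesssim A^{1/p}\Big(\sum_jy_j^\eta\Big)^{1/\eta}\lesssim A^{2/p}(A')^{\frac1\eta-\frac1{a_2}}\simeq A^{1/p}(A')^{1/\eta},
\]
because $(A')^{1/a_2}\simeq(A')^{1/p'}=A^{1/p}$. This proves \eqref{one}.

Let $K_0$ be $K$ without the factors for which $\eta_i=0$. Then $\|K_0(x,y)\|$ is a geometric mean, with weights $\eta_i$, of kernels as in \eqref{one}. Hence $[K_0]_{p,C_1A}\lesssim A^{1/p}\prod_{\eta_i>0}(\bar A\|b_i\|_{\eta_i})$. Passing from $C_1A$ to $2C_1A$ increases both reciprocal exponents by at least $c/\bar A$. By H\"older's and the John--Nirenberg inequalities, each omitted factor then costs $\av{b_i-\av{b_i}_Q}_{C\bar A,Q}\lesssim\bar A\|b_i\|_0$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of the domination in Theorem \ref{th:dom}}
Multiplying $\vec g$ by a unimodular function does not change the convex bodies, so we may move the absolute value outside the integral. The integral is then $\int gT_Kf$, where
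\[
K(x,y)=\langle\tilde\Psi(y)\vec f(y),\Psi^*(x)\vec g(x)\rangle
\]
and $f=g$ is the indicator of a large cube. The product of convex bodies in the statement is $\|K\|^\vee_{r,r,Q}$. Since $K(x,x)=0$, \eqref{diag} and Lemma \ref{lem:diag} let us assume $\|T\|_{L^2\to L^2}\lesssim D^{-1/2}\phi(CD)$.

Apply Lemma \ref{lem:dec} with $a_1=a_2=r$, attaching $|\xi_{3Q,i}|^r$ and $|\zeta_{3Q,i}|^r$ to $Q$. Fix $Q\in\W_k$ and $i$, and normalize both factors to have $L^r$ average $1$ on $3Q$. They are then bounded on $3Q\setminus\Omega_{k+1}$, so the local term is $\lesssim D^{-1/2}\phi(CD)|Q|$.

A cube $P$ meeting both $\{f_{Q,i}\ne0\}$ and $\{g_{Q,i}\ne0\}$ has $k(P)\le k$, so both functions have $L^r$ average $\lesssim1$ on $P$. Thus Lemma \ref{lem:scalar} applies, and $M_rf_{Q,i}\lesssim1$ on $\{g_{Q,i}\ne0\}$. It follows that $|\Lambda(f_{Q,i},g_{Q,i})|\lesssim D^{-1/2}\phi(CD)|Q|$ as well. Undoing the normalization gives the factor $\|K\|^\vee_{r,r,3Q}$. The cubes $3Q$ form a sparse family, with disjoint subsets $Q\setminus\Omega_{k+1}$.\qed

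\subsection{Proof of the strong-type estimates}
We prove a more general statement.

\begin{theorem}\label{th:kernel}
For $K=\sum_{i=1}^N\xi_i\otimes\zeta_i$, $1<p<\infty$ and $A\ge1$,
\[
\|T_K\|_p\lesssim\phi(1)\Big\|\sum_i\xi_i\zeta_i\Big\|_\infty+A^{\vartheta-1/p}\phi(C\bar A)[K]_{p,A}.
\]
\end{theorem}

\begin{proof}
By \eqref{diag} and Lemma \ref{lem:diag}, it suffices to obtain the second term as a bound when $\|T\|_{L^p\to L^p}\lesssim A^{-1/p}\phi(C\bar A)$. By Lemma \ref{lem:auer}, $[K(y,x)]_{p',A'}\simeq[K]_{p,A}$. Both $A^{\vartheta-1/p}$ and $\bar A$ are unchanged when $(p,A)$ is replaced by $(p',A')$. So, by transposition, we may assume $p\le2$. Then $\bar A=A'$ and $\vartheta=1/p'$.

Let $[K]_{p,A}=1$, and let $f,g$ be test functions with $\|f\|_p=\|g\|_{p'}=1$. Use Lemma \ref{lem:auer} with the exponents of $[K]_{p,A}$, and put
\[
F=|f|^p,\quad G=|g|^{p'},\quad\lambda_Q=1+\sum_i|\xi_{3Q,i}|^p,\quad\sigma_Q=1+\sum_i|\zeta_{3Q,i}|^{p'} .
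\]
Then \eqref{ls} holds with $\alpha=A$ and $\beta=A'$. Let $q=p$ if $p<2$ and $q=\frac32$ if $p=2$, and let $D=\lceil C_qA'\rceil$. Take a tower adapted to $F^{1/r}$ and $G^{1/r}$, attaching to $Q$ the functions
\[
\lambda_Q,\qquad\sigma_Q,\qquad(G^{1/q'}\lambda_Q^{1/q})^r,\qquad(F^{1/q'}\sigma_Q^{1/q})^r .
\]
Apply Lemma \ref{lem:dec}, and drop the index $i$.

We have $\lambda_Q,\sigma_Q\lesssim1$ a.e.\ on the sets $3Q\setminus\Omega_{k+1}$. These sets lie in $\Omega_k\setminus\Omega_{k+1}$, so they have bounded overlap over all generations. Hence the local terms add up to at most $C\|T\|_{L^p\to L^p}$, which is acceptable.

If $p<2$, Proposition \ref{prop:sum} bounds the remaining terms by
\[
\phi(CD)(A/D)^{1/p'}\lesssim A^{1/p'-1/p}\phi(CA').
\]

If $p=2$, take finitely many cubes and unimodular numbers $e_Q$ with $e_Q\Lambda(f_Q,g_Q)\ge0$. The function
\[
J(z)=\sum_Qe_Q\,\Lambda\big(f_Q(F/\sigma_Q)^z,\ g_Q(\lambda_Q/G)^z\big)
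\]
is entire and bounded on vertical strips, since the ratios are bounded above and below where $f_Q$, respectively $g_Q$, is nonzero. On $\operatorname{Re}z=\frac16$ the two arguments are bounded in modulus by $F^{2/3}\sigma_Q^{1/3}$ and $G^{1/3}\lambda_Q^{2/3}$. So Proposition \ref{prop:sum} gives $|J(z)|\lesssim\phi(CA)$. On $\operatorname{Re}z=-\frac16$ they are bounded by $F^{1/3}\sigma_Q^{2/3}$ and $G^{2/3}\lambda_Q^{1/3}$. The proposition applied to $T^t$, with $(F,\sigma_Q)$ and $(G,\lambda_Q)$ interchanged, gives the same bound. By the three lines theorem, $\sum_Q|\Lambda(f_Q,g_Q)|=J(0)\lesssim\phi(CA)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:char}(a), \ref{th:transfer} and \ref{th:bloom}]
Apply Theorem \ref{th:kernel} to each matrix entry. In Theorem \ref{th:char}(a) the kernel vanishes on the diagonal. In Theorem \ref{th:transfer} it equals $I_n$ there, and we use \eqref{Wbump}. Theorem \ref{th:bloom} follows from Theorem \ref{th:char}(a) and Proposition \ref{prop:bmo}.
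\end{proof}

\subsection{Proof of Theorem \ref{th:char}(b)}
Let $\psi,\varphi$ be supported in a cube $Q$ and let $Tf=\psi\av{\varphi f}_Q$. By the reverse H\"older inequality,
\begin{equation}\label{rank}
\|T\|_{L^2(w)}=\av{|\psi|^2w}_Q^{1/2}\av{|\varphi|^2w^{-1}}_Q^{1/2}\lesssim[w]_{A_2}^{1/2}\av\psi_{s,Q}\av\varphi_{s,Q},\qquad s\ge C[w]_{A_2}.
\end{equation}

The operators satisfying \eqref{H} for some $\phi$ form a Fr\'echet space with the norms $\|T\|_{(j)}=\sup_{[w]_{A_2}\le j}\|T\|_{L^2(w)}$. Let $K$ now denote one entry of the kernel. For normalized test functions, the functionals $T\mapsto\int gT_Kf$ are continuous, and by hypothesis they are pointwise bounded. By Banach--Steinhaus, $\|T_K\|_p\le C_K\|T\|_{(j)}$ for some $j$ and all $T$.

Take $s>\max\{Cj,p,p'\}$ and use \eqref{rank}. Uniformly in $Q$,
\[
\Big|\fint_Q\fint_Q(\psi g)(x)K(x,y)(\varphi f)(y)\Big|\le C_K'\av\psi_{s,Q}\av g_{p',Q}\av\varphi_{s,Q}\av f_{p,Q}.
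\]
Let $\frac1{a_1}=\frac1p-\frac1s$ and $\frac1{a_2}=\frac1{p'}-\frac1s$. Every test function on $Q$ factors as $\psi g$ with $\av\psi_{s,Q}\av g_{p',Q}=\av{\psi g}_{a_1',Q}$, and likewise as $\varphi f$. Let $K_l$ be $K$ restricted, in both variables, to the set where all its factors are bounded by $l$. Then $\|K_l\|^\vee_{a_1,a_2,Q}\le C_K'$. Lemma \ref{lem:auer} and monotone convergence give $\sup_Q\|K\|_{a_1,a_2,Q}<\infty$. As $a_1>p$ and $a_2>p'$, we have $[K]_{p,A}<\infty$ for large $A$.\qed

\section{Sharpness of the estimates}\label{sec:sharp}

\subsection{The constant in Theorem \ref{th:dom}}
On $\mathbb R$ let $Tf=\chi_{[0,1]}\int_0^1f(y)(\log\frac1y)^{\kappa-1/2}dy$. By \eqref{rank}, \eqref{H} holds with $\phi(t)=C_\kappa t^\kappa$. Take $n=1$, $f=e^D\chi_{[0,e^{-D}]}$ and $b=g=\chi_{[1/2,1]}$. Then $\Delta_{\vec B}=1$ on the product of the supports, and $\int gT_b^mf\gtrsim D^{\kappa-1/2}$.

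Only intervals containing $(\frac14,\frac12)$ contribute to the sparse form, and a sparse family has boundedly many of these at each scale. Since $\|f\|_r\le e$ and $r\le\frac32$, the form is $\lesssim\sum_Q|Q|^{1-2/r}\lesssim1$. So the constant must be $\gtrsim D^{\kappa-1/2}$.

\subsection{Proof of Theorem \ref{th:sharp}}
Triangular weights built on a Cantor set were used for $m=0$ by Bu, Yang and Yuan \cite{BYY}. The example below is of the same type. By duality we may assume $p\le2$. Let $A\ge6$, so that $A'\ge A\ge6$.

Let $E\subset[0,1]$ be the Cantor set obtained by keeping, in each interval $I$, the two end subintervals $I_-,I_+$ of length $|I|/8$. Let $\delta=\min\{1,\operatorname{dist}(\cdot,E)\}$. Call an interval $I$ with $|I|\le1$ \emph{near} if $\operatorname{dist}(I,E)\le|I|$, and \emph{far} otherwise. On a far interval $\delta$ is comparable to a constant and $\delta\ge|I|$. On a near interval $\delta\le2|I|$ and $|\{x\in I:\delta<t\}|\lesssim|I|^{1/3}t^{2/3}$, so
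\begin{equation}\label{cantor}
\av{\delta^{-\gamma}}_I\lesssim\frac{|I|^{-\gamma}}{2/3-\gamma},\qquad0\le\gamma<\tfrac23 .
\end{equation}
For $|I|>1$ the same bound holds with $1$ in the numerator. Hence $[\delta^{-\gamma}]_{A_1}\lesssim(2/3-\gamma)^{-1}$, and $b=\log(1/\delta)$ is in $BMO$.

Put $\varepsilon=\frac1{pA}+\frac1{p'A'}\le\frac16$ and
\[
\lambda=\delta^{-\frac23+\frac1A},\qquad\sigma=\delta^{-\frac23+\frac1{A'}},\qquad u(x)=A^{-1/p}\int_0^x\delta^{-\frac13-\varepsilon}\chi_{[0,1]} .
\]
Define $W=(\Phi^*\Phi)^{p/2}$, where $\Phi=\begin{pmatrix}\lambda^{1/p}&\lambda^{1/p}u\\0&\sigma^{-1/p'}\end{pmatrix}$. Up to unitary factors, $W^{1/p}(x)W^{-1/p}(y)$ equals
\begin{equation}\label{tri}
\Phi(x)\Phi^{-1}(y)=\begin{pmatrix}(\lambda(x)/\lambda(y))^{1/p}&\lambda(x)^{1/p}(u(x)-u(y))\sigma(y)^{1/p'}\\0&(\sigma(y)/\sigma(x))^{1/p'}\end{pmatrix}.
\end{equation}
The diagonal entries have norms $\|\cdot\|_{p,p',I}$ at most $[\lambda]_{A_1}^{1/p}$ and $[\sigma]_{A_1}^{1/p'}$, and both are $\lesssim A^{1/p}$. The corner entry has norm at most $(\int_Iu')\av\lambda_I^{1/p}\av\sigma_I^{1/p'}$. On a near interval, \eqref{cantor} bounds this by
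\[
CA^{-1/p}|I|^{\frac23-\varepsilon}\cdot A^{2/p}|I|^{-\frac23+\varepsilon}=CA^{1/p}.
\]
The same bound holds if $|I|>1$. On a far interval the quantity is $\lesssim|I|/\delta\le1$. Thus $[W]_{A_p}\lesssim A$.

By \eqref{tri}, $\pi\|H_b^m\|_{L^p(W)\to L^p(W)}$ is at least the $L^p$ norm of the operator with kernel
\[
\lambda(x)^{1/p}\,\frac{u(y)-u(x)}{y-x}\,(b(y)-b(x))^m\,\sigma(y)^{1/p'} .
\]
The difference quotient is nonnegative. Let $J_l$ be the union of the middle halves of the gaps removed from the $2^l$ intervals of length $8^{-l}$. Then $\delta\simeq8^{-l}$ on $J_l$. Moreover $\int_{J_l\cap I}\delta^{-2/3}\simeq2^{-k}$ if $I$ is a construction interval of generation $k\le l$. With $D=\lceil A'\rceil$, we test against
\[
g=\delta^{-\frac2{3p'}}\chi_{J_0\cup\dots\cup J_{2D}},\qquad f=\delta^{-\frac2{3p}}\chi_{J_{3D}\cup\dots\cup J_{4D}} .
\]
Then $\|f\|_p\|g\|_{p'}\simeq D$, and $b(y)-b(x)\gtrsim D$ whenever $g(x)f(y)\ne0$.

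Let $I$ be a construction interval of generation $k<D$. Using the sets $J_l$ with $k<l\le k+A$ in the first integral, we find
\[
\int_{I_-}\lambda^{1/p}g\gtrsim A\,2^{-k}8^{-\frac k{pA}},\qquad\int_{I_+}\sigma^{1/p'}f\gtrsim D\,2^{-k}.
\]
Since $\delta\le8^{-k}$ on $I$, the difference quotient is at least $A^{-1/p}2^k8^{k/(pA)}$ on $I_-\times I_+$. So this rectangle contributes $\gtrsim A^{1/p'}D^{m+1}2^{-k}$. The rectangles are disjoint and the integrand is nonnegative. Summing over the $2^k$ intervals and over $k<D$, and dividing by $\|f\|_p\|g\|_{p'}$, we obtain
\[
\|H_b^m\|_{L^p(W)\to L^p(W)}\gtrsim A^{1/p'}D^{m+1}\simeq A^\vartheta\bar A^{\,m+1}.
\]
This completes the proof.\qed

\end{document}
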